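\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotic stability of ground states]{Asymptotic stability of ground states for a Sobolev critical Schr\"odinger equation and for mass subcritical pure powers}
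\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$i\partial_tu+\Delta u+\mu|u|^{q-2}u+|u|^{2^*-2}u=0,\qquad (t,x)\in\R\times\R^N,$$
where $3\le N\le10$, $\mu>0$, and $q<2+4/N$ is close to $2+4/N$. Jeanjean, Jendrej, Le and Visciglia proved that its ground states of prescribed mass are orbitally stable. We show that, outside a closed countable set of masses, they are asymptotically stable. After a small and slightly localized perturbation, with no symmetry, the solution converges in $H^1$ to the sum of a moving ground state and a free wave. The same holds for the pure power equation, outside a closed countable set of exponents. The Fermi golden rule, whose order is arbitrarily large here, is proved and not assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long time behavior of solutions near the ground states of
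\begin{equation}\label{NLS}
i\partial_tu+\Delta u+\mu|u|^{q-2}u+|u|^{2^*-2}u=0,\qquad (t,x)\in\R\times\R^N,
\end{equation}
and of the pure power equation
\begin{equation}\label{pure}
i\partial_tu+\Delta u+|u|^{q-2}u=0 .
\end{equation}
Here $N\ge3$, $\mu>0$, $2<q<2+4/N$ and $2^*=2N/(N-2)$. By a \emph{profile of frequency} $\omega$ we mean a positive radial $Q\in H^1$ such that $e^{i\omega t}Q$ is a solution. For \eqref{pure} there is one profile for each $\omega>0$ \cite{Kw}, and it is orbitally stable \cite{CL}.

The energy of \eqref{NLS},
$$F_\mu(u)=\frac12\|\nabla u\|_2^2-\frac\mu q\|u\|_q^q-\frac1{2^*}\|u\|_{2^*}^{2^*},$$
is unbounded from below on $S(c)=\{u\in H^1:\|u\|_2^2=c\}$. Following work of Soave \cite{So}, Jeanjean, Jendrej, Le and Visciglia \cite{JJLV} found explicit $c_0,\rho_0>0$ such that, for $c\in(0,c_0)$ and $V(c)=\{u\in S(c):\|\nabla u\|_2^2<\rho_0\}$,
\begin{equation}\label{well}
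\inf_{V(c)}F_\mu<0<\inf_{\partial V(c)}F_\mu .
\end{equation}
They showed that the set $\mathcal M_c$ of minimizers on $V(c)$ is nonempty, coincides with the set of ground states, and is orbitally stable, global existence included. They also conjectured that solutions of negative energy in $V(c)$ split asymptotically into a ground state and a scattering part. Near $\mathcal M_c$ this is the problem of asymptotic stability.

That problem has a well developed conditional theory, see \cite{BP,GS,Cu,Ba}. Eigenvalues in the spectral gap of the linearized operator, called internal modes, are expected to lose energy to radiation through a nonlinear resonance \cite{Si,SW}. One assumes that the coefficient of this resonance is not zero, which is the \emph{Fermi golden rule}. One also assumes that the nonlinearity is smooth and at least mass critical near $0$. For \eqref{NLS} and \eqref{pure} the first assumption was unverified and the second is false. Low powers have been treated for small solitons trapped by a potential, without internal modes \cite{KM}. On the line, convergence on bounded sets is known for some explicit equations with an internal mode \cite{Ma,CM2}. The work closest to ours is that of Cuccagna and Maeda \cite{CM3}. For pure powers on the line, and under numerically observed spectral hypotheses, they obtain the golden rule of order three for generic exponents and assume the one of order four. To our knowledge, in dimension $N\ge3$ asymptotic stability was not known for any ground state of \eqref{NLS} or \eqref{pure}.

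We set
$$\e:=\frac2{q-2}-\frac N2>0,\qquad \|u\|_{\Sigma_\sigma}:=\|u\|_{H^1}+\|\jx^\sigma u\|_2 .$$

\begin{definition}
A profile $Q$ is asymptotically stable in $\Sigma_\sigma$ if the following holds for all $u_0$ in a $\Sigma_\sigma$-neighborhood of $Q$. The solution with $u(0)=u_0$ is global, and there are a profile $Q_+$ of frequency $\omega_+$, $v_+\in\R^N$, $u_+\in H^1$ and $C^1$ functions $\theta,y$ such that, as $t\to+\infty$,
$$\big\|u(t)-e^{i\theta(t)}\big(e^{iv_+\cdot x}Q_+\big)(\cdot-y(t))-e^{it\Delta}u_+\big\|_{H^1}\to0,\qquad \dot\theta\to\omega_++|v_+|^2,\qquad\dot y\to2v_+ .$$
Moreover $(Q_+,v_+,u_+)\to(Q,0,0)$ in $H^1\times\R^N\times H^1$ as $u_0\to Q$.
\end{definition}

Our main results are the following.

\begin{theorem}\label{thm1}
Let $3\le N\le10$. There is $q_N\in(2,2+4/N)$ such that, for every $q\in(q_N,2+4/N)$ and every $\mu>0$, the following holds for all $c\in(0,c_0)$ outside a relatively closed countable set. The set $\mathcal M_c$ is the orbit of one profile, and this profile is asymptotically stable for \eqref{NLS} in $\Sigma_\sigma$ for every $\sigma>\e$. The limit $Q_+$ belongs to $\mathcal M_{c_+}$ for some $c_+\in(0,c_0)$.
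\end{theorem}

\begin{theorem}\label{thm2}
Let $3\le N\le10$. For all $q\in(q_N,2+4/N)$ outside a relatively closed countable set, all the profiles of \eqref{pure} are asymptotically stable in $\Sigma_\sigma$ for every $\sigma>\e$. For these $q$, the exceptional masses of Theorem \ref{thm1} stay away from $0$.
\end{theorem}

\begin{remark}\rm
(i) The weight is arbitrarily weak when $q$ is close to $2+4/N$, and $\sigma=\e$ is the threshold given by scaling. For $\sigma<\e$ the profiles tend to $0$ in $\Sigma_\sigma$ as $\omega\to0$, so even small data need not scatter. Theorem \ref{thm2} is false for $\sigma=0$, as one sees from a two-soliton of \cite{MM} whose second soliton is small.

(ii) We use Li's description \cite{Li} of the linearized spectrum at the single exponent $q=2+4/N$, recalled in Theorem \ref{Li}. Its proof relies on the Merle--Rapha\"el spectral property, established with numerical help for $N\le10$ \cite{FMR,YRZ}. This explains the bound on $N$. Nothing else below is numerical. For the absence of non-threshold embedded eigenvalues in all dimensions, see \cite{Kim}.

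(iii) The conjecture of \cite{JJLV} is obtained only near $\mathcal M_c$ and in the stated range. We do not know whether the exceptional parameters are true exceptions.
\end{remark}

Let us describe the proof. At frequency $1$ there is one internal mode, with a small eigenvalue $\lambda$. The first harmonic that radiates has order $n=\lceil1/\lambda\rceil$, so the golden rule coefficient comes out of a recursion of unbounded length. We do not compute it. Its vanishing means that the $n$-th term of a formal expansion decays abnormally fast in space. This condition is analytic in the parameters, and it still makes sense when $n\lambda<1$, where the $n$-th harmonic does not radiate. We can therefore keep $n$ fixed and continue it to $\lambda\to0$. In that limit the oscillation is, to leading order, a modulation of the phase. Every harmonic then becomes a nonzero multiple of the ground state, and positivity rules out fast decay. For \eqref{pure} the limit is $q\to2+4/N$. For \eqref{NLS} it can be reached with $q$ fixed, because the Sobolev critical term creates a turning point of the mass.

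The second difficulty is that a mass subcritical term cannot be controlled by Strichartz norms. One needs an extra decay $t^{-s}$ with $2s>\e$. The radiation is fed by the slowly decaying internal mode, which only allows $2s<1/(n-1)$. These requirements are compatible because $\lambda\gtrsim\sqrt\e$, a bound that we deduce from \eqref{well}.

Our approximate solution is a refined profile in the sense of \cite{CM1}, and the sign of the damping comes from the Hamiltonian structure as in \cite{Cu}. The treatment of the time dependent linearized operator follows an idea of Beceanu \cite{Be}. The small eigenvalue goes back to \cite{CP,CGNT}, and the estimates beyond the admissible range are in the spirit of \cite{CW,Fo}.

Section \ref{S2} describes the ground states and the spectrum. The golden rule is proved in Section \ref{S3} and the linear estimates in Section \ref{S4}. Section \ref{S5} contains the proofs of Theorems \ref{thm1} and \ref{thm2}.

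\medskip
\noindent{\bf Notation:} We put $\langle u,v\rangle=\Re\int u\bar v$, $\Omega(u,v)=\langle iu,v\rangle$, $\vec u=(u,\bar u)$ and $\sigma_3=\operatorname{diag}(1,-1)$. The Hermitian product of $L^2(\R^N,\C^2)$ is $(\cdot|\cdot)$, so that $\Omega(u,v)=\frac i2(\sigma_3\vec u|\vec v)$. We let $L^2_\pm=\jx^{\mp N}L^2$. Finally $\cB_\rho$ is the Banach space of continuous radial functions $h$ with $\sup e^{\rho|x|}|h|<\infty$.

\section{The ground states and their internal mode}\label{S2}

Let $\kappa=(2^*-q)/(q-2)$, $p=q-1$ and $p^*=2^*-1$. The substitution $u=(\omega/\mu)^{1/(q-2)}\tilde u(\omega t,\sqrt\omega x)$ turns \eqref{NLS} into
\begin{equation}\label{eq}
i\partial_tu+\Delta u+g(u)=0,\qquad g(u)=f(|u|^2)u:=|u|^{p-1}u+\nu|u|^{p^*-1}u,
\end{equation}
with $\nu=\mu^{-1-\kappa}\omega^\kappa$, and it turns the frequency $\omega$ into $1$. Equation \eqref{pure} is the case $\nu=0$. We denote by $E$ the energy of \eqref{eq}, and we use $(\e,\nu)$ as parameters.

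Let $Q_*$ be the profile of frequency $1$ for $\e=\nu=0$. It is unique, it is nondegenerate among real radial functions, and it is comparable to $\jx^{-(N-1)/2}e^{-|x|}$ \cite{Kw,We}. The explicit kernel shows that $(k^2-\Delta)^{-1}$ is bounded on $\cB_\rho$ and on $e^{-\rho|x|}L^2$ for $0\le\rho<k$. It also shows that $(1-\Delta)^{-1}$ maps $\cB_\rho$ into $Q_*\cB_0$ for $\rho>1$.

\begin{lemma}\label{branch}
For $(\e,\nu)$ near $0$ there is a profile $Q=Q^{\e,\nu}$ of frequency $1$ such that $Q/Q_*\in\cB_0$ is analytic in $(\e,\nu)$ and $Q^{0,0}=Q_*$. It is the only one in a fixed $H^1$-neighborhood of $Q_*$. Each derivative of $Q$ in $(x,\e,\nu)$ is $O(Q)$.
\end{lemma}

\begin{proof}
The map $h\mapsto h-Q_*^{-1}(1-\Delta)^{-1}(Q_*^ph^p+\nu Q_*^{p^*}h^{p^*})$ is holomorphic in $(h,\e,\nu)$ near $(1,0,0)\in\cB_0\times\C^2$. Its derivative in $h$ is the identity minus a compact operator. To see this, truncate the potential, and note that a radial source with compact support produces a multiple of the Green function outside a ball. The derivative is injective by nondegeneracy, so the implicit function theorem applies. Uniqueness holds because the derivative of $v\mapsto(1-\Delta)v-g(v)$, from real radial $H^1$ to $H^{-1}$, is continuous in $(v,\e,\nu)$ and invertible at $(Q_*,0,0)$. The last claim follows from Cauchy's estimates and interior elliptic estimates.
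\end{proof}

For $\omega$ near $1$, equation \eqref{eq} has the profiles $Q_\omega=\omega^{1/(q-2)}Q^{\e,\nu\omega^\kappa}(\sqrt\omega\,\cdot)$, of mass
\begin{equation}\label{mass}
M(\omega)=\omega^\e\,\mathsf m(\e,\nu\omega^\kappa),\qquad\mathsf m(\e,\nu):=\|Q^{\e,\nu}\|_2^2 .
\end{equation}
We write $\dot Q=\partial_\omega Q_\omega|_{\omega=1}$. With $V_2=f'(Q^2)Q^2$ and $V_1=f(Q^2)+V_2$, the linearized operators are
$$L_\pm=1-\Delta-V_1\mp V_2,\qquad\cH=\cH_0-\sigma_3\cV,\qquad\cH_0=\sigma_3(1-\Delta),\qquad\cV=\begin{pmatrix}V_1&V_2\\V_2&V_1\end{pmatrix}.$$
We have $L_-\ge0$, $\ker L_-=\C Q$ and $L_+\dot Q=-Q$. We let $L_-^{-1}$ be the inverse of $L_-$ on $Q^\perp$, extended by $L_-^{-1}Q=0$. By the Fredholm alternative, $L_\pm^{-1}$ are bounded on $\cB_\rho$ for $0<\rho<1$, and they are analytic in $(\e,\nu)$. We put $b=\int\dot Q\,L_-^{-1}\dot Q>0$.

\begin{lemma}\label{mode}
There are $\e_0>0$ and a function $\nu_*(\e)$, comparable to $\e$, with the following properties. On
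$$\cO:=\{0<\e<\e_0,\ 0\le\nu<\nu_*(\e)\}$$
the operator $\cH$ has an eigenvalue $\lambda>0$ with a real radial eigenvector $(\phi_{10},\phi_{01})$, both analytic in $(\e,\nu)$. One has $\partial_\e\lambda>0>\partial_\nu\lambda$ and
\begin{gather}
2b\lambda^2\big(1+O(\lambda^2)\big)=M'(1)=\e\|Q_*\|_2^2-\tfrac2{N-2}\,\nu\|Q_*\|_{2^*}^{2^*}+O(\e^2+\nu^2),\label{lambda}\\
\|\phi_{10}\|_2^2-\|\phi_{01}\|_2^2=1,\qquad\textstyle\int Q(\phi_{10}+\phi_{01})=0,\qquad\int Q(\phi_{10}-\phi_{01})\ne0.\label{norm}
\end{gather}
Moreover $\lambda\to0$ as $\nu\to\nu_*(\e)$, and at $\nu=\nu_*(\e)$ one has $M'(1)=0$ and $M''(1)<0$.
\end{lemma}

\begin{proof}
At the origin, $\partial_\nu\mathsf m=2\int QL_+^{-1}Q^{p^*}=-2\int\dot QQ^{p^*}=-\|Q_*\|_{2^*}^{2^*}$ and $\kappa=2/(N-2)$. Thus \eqref{mass} gives the expansion of $M'(1)$, for all small $(\e,\nu)$.

For small $\Lambda$ let $A=(L_+-\Lambda L_-^{-1})^{-1}Q$. Then $\int QA=-\frac12M'(1)+b\Lambda+O(\Lambda^2)$. Hence $\int QA=0$ has an analytic solution $\Lambda(\e,\nu)$, equal to $M'(1)$ times a positive analytic function. In particular $\partial_\e\Lambda>0>\partial_\nu\Lambda$ near the origin. Let $\nu_*(\e)$ be the zero of $\Lambda(\e,\cdot)$, and let $\lambda=\sqrt\Lambda$ on $\cO$. With $B=\lambda^{-1}Q+\lambda L_-^{-1}A$ we have $L_+A=\lambda B$, $L_-B=\lambda A$ and $\int AB>0$. So a multiple of $(A+B,A-B)$ is an eigenvector satisfying \eqref{norm}. Finally, at $\nu=\nu_*(\e)$,
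$$M''(1)=(\e+\kappa\nu\partial_\nu)^2\mathsf m=\kappa^2\nu\,\partial_\nu\mathsf m+O(\e^2)<0.\qedhere$$
\end{proof}

We shall decrease $\e_0=\e_0(N)$ finitely many times. In particular we assume that $p>4/3$ and $\lambda<1/7$ on $\cO$.

\begin{theorem}[Li {\cite[Theorem 1.1]{Li}}]\label{Li}
Let $3\le N\le10$ and $\e=\nu=0$. Then $0$ is the only eigenvalue of $\cH$, embedded or not, and it has algebraic multiplicity $2N+4$. The equations $\cH\psi=\pm\psi$ have no nonzero solution with $\jx^{-s}\psi\in L^2$ for all $s>1/2$.
\end{theorem}

For $t>0$ the operator $e^{-it\cH_0}:L^2_+\to L^2_-$ is compact, with norm $O(\langle t\rangle^{-N/2})$. Hence
$$R_0(\tau)=(\cH_0-\tau)^{-1}=i\int_0^\infty e^{it\tau}e^{-it\cH_0}\,dt:L^2_+\to L^2_-$$
is compact, is continuous on $\Im\tau\ge0$, and tends to $0$ at infinity. For real $\tau$ and $F=(F_1,F_2)$, the quantity
\begin{equation}\label{flux}
\tau\,\Im(\sigma_3R_0(\tau)F|F)
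\end{equation}
vanishes if $|\tau|<1$. If $\tau>1$ it is a positive multiple of the integral of $|\hat F_1|^2$ over the sphere of radius $\sqrt{|\tau|-1}$. If $\tau<-1$ the same is true with $F_2$. So if $|\tau|>1$, $F$ decays exponentially and \eqref{flux} vanishes, then $R_0(\tau)F\in L^2$.

\begin{lemma}\label{spec}
On $\cO$, the operator $I-R_0(\tau)\sigma_3\cV$ is invertible on $L^2_-$ for $\Im\tau\ge0$, $|\tau|\ge1/2$. The spectrum of $\cH$ in $\{|\tau|<1/2\}$ is $\{0,\pm\lambda\}$. The range of the corresponding Riesz projection $P_d$ is spanned by the vectors $\vec h$ with
\begin{equation}\label{basis}
h\in\{iQ,\ \dot Q,\ \partial_lQ,\ ix_lQ,\ \phi_{10}+\phi_{01},\ i(\phi_{10}-\phi_{01})\},\qquad1\le l\le N.
\end{equation}
\end{lemma}

\begin{proof}
Let first $\e=\nu=0$, $\tau\ne0$, and $\psi=R_0(\tau)F$ with $F=\sigma_3\cV\psi$. If $\tau$ is real and $|\tau|>1$, then $(\sigma_3\psi|F)=(\psi|\cV\psi)$ is real, so $\psi\in L^2$. If $\tau=\pm1$, then $\psi=O(|x|^{2-N})$. In the other cases $\psi\in L^2$ trivially. Theorem \ref{Li} gives $\psi=0$. The inverse therefore exists and is bounded for $|\tau|\ge1/2$, and this persists for small $(\e,\nu)$. The total multiplicity $2N+4$ inside $\{|\tau|<1/2\}$ persists too. It is exhausted by the $2N+2$ generalized null vectors and the eigenvectors for $\pm\lambda$.
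\end{proof}

Since $\cH^*=\sigma_3\cH\sigma_3$, the form $\Omega$ is nondegenerate on the real span of \eqref{basis}, and $P_d$ acts on vectors $\vec u$ as the $\Omega$-orthogonal projection onto that span.

It remains to locate the ground states of \eqref{NLS} in $\cO$.

\begin{proposition}\label{min}
Let $\e<\e_0$ and $c\in(0,c_0)$. Then $\mathcal M_c$ is the orbit of a single profile. After rescaling to frequency $1$, this profile is $Q^{\e,\nu}$ with $(\e,\nu)\in\cO$ and $\lambda>\e$. The map $c\mapsto\nu$ is an increasing homeomorphism onto an interval $(0,\nu_0)$.
\end{proposition}

\begin{proof}
By \cite[Remark 1.4]{JJLV} and \cite{GNN}, any element of $\mathcal M_c$ is, up to phase and translation, a profile of positive frequency. Let $v$ be its rescaling to frequency $1$; we rescale $V(c)$ accordingly. Put
$$P=\tfrac1q\|v\|_q^q,\qquad D=\tfrac\nu{2^*}\|v\|_{2^*}^{2^*},\qquad\alpha=2^*-2,\qquad\delta=(q-2)\e .$$
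The Nehari and Pohozaev identities read $\|\nabla v\|_2^2=(2-\delta)P+2^*D$ and $\|v\|_2^2=(q-2+\delta)P$. Thus $2E(v)=\alpha D-\delta P$, and this is negative by \eqref{well}. Let $v_s=s^{N/2}v(s\,\cdot)$, choose $s$ with $v_s\in\partial V(c)$, and put $t=\log s-\frac12$. By \eqref{well},
$$0<s^{-2}E(v_s)=P\big(1-\tfrac\delta2-s^{-\delta}\big)-D\big(s^\alpha-1-\tfrac\alpha2\big)\le\delta Pt-D\max\{\alpha t,\alpha e^{\alpha/2}t\}.$$
The first term of the maximum forces $t>0$. The second then gives
\begin{equation}\label{gap}
\alpha D<e^{-\alpha/2}\delta P .
\end{equation}
In particular $\|v\|_{H^1}^2$, $\|v\|_2^2$ and $P$ are comparable, and they are bounded below by Sobolev's inequality.

Let $E^0\ge E$ be the energy without its critical term. Suppose that $\|h\|_2=\|v\|_2$ and $E^0(h)<0$. Then $E(h_s)<0$ for all $s\le1$, so $h\in V(c)$ by \eqref{well}. Hence $E^0(h)\ge E(v)\ge-C\e\|v\|_2^2$ for every $h$ with the mass of $v$. Taking for $h$ a multiple of $Q_*$, we get $\|v\|_2\lesssim1$. H\"older's inequality now gives $\|v\|_{2^*}\gtrsim1$, so $\nu\lesssim\e$ by \eqref{gap}. By radial compactness, the equation $v=(1-\Delta)^{-1}g(v)$ and the uniqueness of $Q_*$, we have $v\to Q_*$ in $H^1$ as $\e\to0$, uniformly in $c$ and $\mu$. Thus $v=Q^{\e,\nu}$ by Lemma \ref{branch}.

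The expansion of $M'(1)$ in \eqref{lambda}, together with \eqref{gap}, yields
$$M'(1)=\delta P-\big(1+\tfrac\alpha2\big)\alpha D+o(\e)\ge\Big(1-\big(1+\tfrac\alpha2\big)e^{-\alpha/2}\Big)\delta P+o(\e)\gtrsim\e .$$
So $\nu<\nu_*(\e)$ and $\lambda\gtrsim\sqrt\e$, whence $\lambda>\e$. Finally $c=C(\mu,q)\,\nu^{\e/\kappa}\mathsf m(\e,\nu)$. The derivative of this function of $\nu$ has the sign of $M'(1)$, which is positive on $(0,\nu_*(\e))$. The remaining claims follow.
\end{proof}

\section{The Fermi golden rule}\label{S3}

For an integer $n\ge2$ let $\cO_n=\{(\e,\nu)\in\cO:(n-1)\lambda<1\}$. We stress that $n\lambda>1$ is not required. We first build an approximate solution, in which $z\in\C$ is the amplitude of the internal mode.

\begin{lemma}\label{profile}
On $\cO_n$ there are real radial functions $\phi_{jk}$, $2\le j+k\le n-1$, and a real polynomial $\ell$ with $\ell(0)=\lambda$, such that $\phi=Q+\sum_{1\le j+k\le n-1}z^j\bar z^k\phi_{jk}$ satisfies, for each $x$,
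\begin{equation}\label{res}
\varrho:=(1-\Delta)\phi-g(\phi)-\ell(|z|^2)(z\partial_z-\bar z\partial_{\bar z})\phi=\sum_{j+k=n}z^j\bar z^k\varrho_{jk}+O(|z|^{n+1}).
\end{equation}
Each $\phi_{jk}$ lies in $\cB_\rho$ for some $\rho>1-(j+k)\lambda$. The $\varrho_{jk}$ decay exponentially, and $\varrho_{n0},\varrho_{0n}\in\cB_\rho$ for all $\rho<p-n\lambda$. Locally, these functions are analytic in $(\e,\nu)$ with values in the stated spaces. Their derivatives in $x$ obey the same bounds.
\end{lemma}

\begin{proof}
For $0\le d\le n-1$, the operator $R_0(d\lambda)$ is bounded on $\cB_\rho^2$ and $R_0(d\lambda)\sigma_3\cV$ is compact there, provided $0<\rho<\sqrt{1-d\lambda}$. Since $\sqrt{1-\lambda}>1-\lambda$, the claims hold for $j+k=1$.

Let $m=j+k\ge2$ and $d=j-k\ge0$. The coefficients of $z^j\bar z^k$ in $\varrho$ and $\bar\varrho$ vanish if
$$\sigma_3(\cH-d\lambda)(\phi_{jk},\phi_{kj})-\mathbf 1_{d=1}\,\ell_k\,\sigma_3(\phi_{10},\phi_{01})=\text{known terms},$$
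where $\ell_k$ is the $k$-th coefficient of $\ell$. The known terms are of two kinds. The first are multiples of $Q^{\beta-l}\phi_{j_1k_1}\cdots\phi_{j_lk_l}$ with $\beta\in\{p,p^*\}$, $l\ge2$ and total degree $m$. They lie in $\cB_\rho$ for $\rho<p-m\lambda$. The second are multiples of coefficients of degree at most $m-2$, and they are absent if $k=0$. All of them lie in some $\cB_\rho$ with $\rho>1-m\lambda$, and for $m\le n-1$ we may take $\rho<\sqrt{1-d\lambda}$.

If $d\ge2$ the equation is solvable by Lemma \ref{spec}. If $d=0$ we apply $L_+^{-1}$. If $d=1$ the solvability condition determines $\ell_k$, by \eqref{norm}, and we take the solution orthogonal to the kernel. These operations are analytic in the parameters, and interior elliptic estimates give the bounds on derivatives. At degree $n$ only the known terms remain.
\end{proof}

\begin{definition}\label{reg}
A point of $\cO_n$ is \emph{$n$-degenerate} if the equation
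\begin{equation}\label{next}
\sigma_3(\cH-n\lambda)\psi=-(\varrho_{n0},\varrho_{0n})
\end{equation}
has a radial solution with $e^{\rho|x|}\psi\in L^2$ for some $\rho>k_n:=\sqrt{\max\{1-n\lambda,0\}}$. A point of $\cO$ is \emph{regular} if $1/\lambda$ is not an integer and the point is not $n$-degenerate for $n=\lceil1/\lambda\rceil$.
\end{definition}

We shall see in Lemma \ref{Gamma} that the golden rule holds at regular points. The goal of this section is the next statement.

\begin{theorem}\label{FGR}
The regular points form a relatively open subset of $\cO$. On the segment $\cO\cap\{\nu=0\}$, and on each segment $\cO\cap\{\e=\mathrm{const}\}$, all but countably many points are regular.
\end{theorem}

Its proof rests on two lemmas.

\begin{lemma}\label{analytic}
Near any point of $\cO_n$, the set of $n$-degenerate points is the zero set of an analytic map with values in a Hilbert space.
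\end{lemma}

\begin{proof}
We have $k_n<p-n\lambda$. Indeed, if $n\lambda\le1$ then $k_n\le1-n\lambda+\frac14$, and otherwise $k_n=0$ and $n\lambda<8/7$. So we can fix $\rho$ such that, near the given point,
$$k_n<\rho<\min\{p-n\lambda,\sqrt{1+n\lambda}\}.$$
Let $T=\sigma_3(\cH-n\lambda)$. We claim that, for $k_n<\rho'<\rho$ and radial $\psi$,
\begin{equation}\label{semi}
\|e^{\rho\jx}\psi\|_{H^2}\lesssim\|e^{\rho\jx}T\psi\|_2+\|e^{\rho'\jx}\psi\|_2
\end{equation}
whenever the right side is finite.

Put $F=T\psi+\cV\psi$. Since $\cV=O(e^{-|x|/3})$, we control $e^{\rho''|x|}F$ in $L^2$ for $\rho''=\min\{\rho,\rho'+\frac13\}$. The same then holds for $\psi_2=(1+n\lambda-\Delta)^{-1}F_2$. The function $h=r^{(N-1)/2}\psi_1$ solves
$$-h''+\Big(1-n\lambda+\frac{(N-1)(N-3)}{4r^2}\Big)h=r^{(N-1)/2}F_1 .$$
No nonzero solution of the homogeneous equation lies in $e^{-\rho'r}L^2(1,\infty)$. Hence on $(1,\infty)$ the function $h$ is given by variation of constants from $+\infty$. The kernel of that formula is $O(e^{\rho'(r'-r)})$ for $r'\ge r\ge1$, so it is bounded on $e^{-\rho''r}L^2(1,\infty)$. We have improved $\rho'$ to $\rho''$. Iteration and elliptic regularity give \eqref{semi}.

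Now view $T$ as an analytic family of operators from $e^{-\rho\jx}H^2_{\rm rad}$ to $e^{-\rho\jx}L^2_{\rm rad}$. By \eqref{semi}, a point is $n$-degenerate exactly when $G=(\varrho_{n0},\varrho_{0n})$ is in the range of $T$. This range is closed, because the last norm in \eqref{semi} is compact with respect to the first. Also $T$ is injective, by Lemma \ref{spec}. Let $T^\dagger$ be a bounded left inverse of $T$ at the given point. Nearby, $T^\dagger T$ is invertible, and $G$ is in the range of $T$ if and only if $G-T(T^\dagger T)^{-1}T^\dagger G=0$.
\end{proof}

\begin{lemma}\label{slow}
Fix $n\ge2$. There is no sequence of $n$-degenerate points along which
\begin{itemize}
\item[(a)] $\nu=0$ and $\e\to0$, or
\item[(b)] $\e\in(0,\e_0)$ is fixed and $\nu\to\nu_*(\e)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose there is one. Along it $\lambda\to0$, and all constants below are uniform.

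\textbf{Step 1. Removing the phase.} We work with formal series in $z$ modulo $z^{n+1}$. We write $X_m$ or $[X]_m$ for the coefficient of $z^m$ in $X$, and $\partial=z\partial_z$. With $\psi=(\psi_1,\psi_2)$ from Definition \ref{reg}, let
$$U=Q+\sum_{m=1}^{n-1}z^m\phi_{m0}+z^n\psi_1,\qquad W=Q+\sum_{m=1}^{n-1}z^m\phi_{0m}+z^n\psi_2 .$$
The terms without $\bar z$ in \eqref{res} and in its conjugate, together with \eqref{next}, give
\begin{equation}\label{UW}
\big(1-\Delta-f(UW)\big)U=\lambda\partial U,\qquad\big(1-\Delta-f(UW)\big)W=-\lambda\partial W .
\end{equation}
It follows that $\partial\int UW=0$. Define a scalar series $\Theta$ by $\Theta_0=0$ and $e^{2\Theta}=\int QU/\int QW$. Then define $A,B,\chi$ by
$$U=e^\Theta(A+\lambda B),\qquad W=e^{-\Theta}(A-\lambda B),\qquad\chi=\lambda\partial\Theta .$$
We have $A_0=Q$, $B_0=0$ and $\int QB=0$. With $L=1-\chi-\Delta-f(A^2-\lambda^2B^2)$ we obtain
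\begin{equation}\label{AB}
LA=\lambda^2\partial B,\qquad LB=\partial A,\qquad\textstyle\int(A^2-\lambda^2B^2)=M(1).
\end{equation}
By \eqref{norm}, $\chi_1\ne0$. After rescaling $z$ we may assume $\chi_1=\varsigma$, where $\varsigma=1$ in case (a) and $\varsigma=\lambda^2$ in case (b). Let $\tilde Q$ be the formal Taylor expansion of $Q_{1-\chi}$, so that $(1-\chi-\Delta-f(\tilde Q^2))\tilde Q=0$. We write $A=\tilde Q+\lambda^2C$.

\textbf{Step 2. The size of the coefficients.} Fix $\rho<1<\rho_1$ with $\rho_1<\frac43-n(1-\rho)$. For small $\lambda$ all the coefficients lie in $\cB_\rho$, whose norm we denote by $\|\cdot\|$. For $l\le n$ and $\beta\in\{p,p^*\}$,
\begin{equation}\label{prod}
\|Q^{\beta-l}h_1\cdots h_l\|_{\cB_{\rho_1}}\lesssim\|h_1\|\cdots\|h_l\| .
\end{equation}
We claim that $|\chi_m|+\|B_m\|+\|C_m\|\lesssim\varsigma$ for $1\le m\le n$.

Assume this for the indices smaller than $m$. Subtract the equation of $\tilde Q$ from the first equation in \eqref{AB} and divide by $\lambda^2$. At order $m$, each term that contains no coefficient of index $m$ has at least two factors with indices in $[1,m-1]$. The same is true in the second equation. By \eqref{prod},
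$$L_+C_m=mB_m+O(\varsigma^2),\qquad L_-B_m=m\big(-\chi_m\dot Q+\lambda^2C_m\big)+O(\varsigma^2).$$
Since $B_m\perp Q$ and $L_+^{-1}Q=-\dot Q$, we deduce
$$\|B_m\|+\|C_m\|\lesssim|\chi_m|+\varsigma^2,\qquad\textstyle\int QC_m=bm^2\chi_m+O(\lambda^2|\chi_m|+\varsigma^2).$$
This proves the claim for $m=1$. The last equation in \eqref{AB} gives $[M(1-\chi)]_m+2\lambda^2\int QC_m=O(\lambda^2\varsigma^2)$. In view of \eqref{lambda}, this reads
\begin{equation}\label{rec}
2b\lambda^2\big(m^2-1+O(\lambda^2)\big)\chi_m=-\sum_{l=2}^m\frac{(-1)^l}{l!}M^{(l)}(1)\,[\chi^l]_m+O(\lambda^2\varsigma^2).
\end{equation}
In case (a) we have $M(\omega)=\omega^\e M(1)$, so $M^{(l)}(1)=O(\e)=O(\lambda^2)$, and $\chi_m=O(1)$. In case (b) the right side is $O(\lambda^4)$, so $\chi_m=O(\lambda^2)$. The claim is proved.

In case (b), \eqref{rec} also shows that $\chi_m/\lambda^2$ has a limit $\hat\chi_m$, where
$$\hat\chi_1=1,\qquad4b(m^2-1)\hat\chi_m=-M''(1)\sum_{l=1}^{m-1}\hat\chi_l\hat\chi_{m-l}.$$
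Here $b$ and $M''(1)$ are taken at $\nu=\nu_*(\e)$. Since $M''(1)<0$, every $\hat\chi_m$ is positive.

\textbf{Step 3. Positivity.} Let $F=[f(UW)U]_n$. By \eqref{UW}, $(k_n^2-\Delta)U_n=F$. Since $U_n$ decays at an exponential rate larger than $k_n$, integration by parts gives
\begin{equation}\label{zero}
\int Fe^{k_nx_1}dx=0 .
\end{equation}
By Step 2 and \eqref{prod}, $f(UW)U=e^\Theta\big(g(Q)+\sum_{m\ge1}z^mO(\varsigma)\big)$ in $\cB_{\rho_1}$, and $\Theta_m=\chi_m/(m\lambda)$. In case (a) we have $\lambda^m[e^\Theta]_m\to1/m!$, so $n!\,\lambda^nF-g(Q)\to0$ in $\cB_{\rho_1}$. In case (b) we have $\Theta_m=O(\lambda)$, so $n(\lambda\hat\chi_n)^{-1}F-g(Q)\to0$ in $\cB_{\rho_1}$. As $k_n\to1<\rho_1$, \eqref{zero} implies $\int g(Q)e^{x_1}dx=0$ for the limiting profile. This is impossible, because $g(Q)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FGR}]
Openness follows from Lemma \ref{analytic}. On each of the segments $\lambda$ is strictly monotone, so $1/\lambda$ is an integer at countably many points only. For the same reason, the segment meets $\cO_n$ in an interval, one end of which is the limit (a) or (b). By Lemma \ref{analytic} and connectedness, the $n$-degenerate points either fill this interval or are isolated in it. Lemma \ref{slow} excludes the first case. We conclude by taking the union over $n$.
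\end{proof}

\section{Linear estimates with a weight in time}\label{S4}

From now on we fix a regular point $(\e,\nu)$ and $n=\lceil1/\lambda\rceil\ge8$. Constants may depend on them. We add a damping on the discrete spectrum by setting $\cW=-\sigma_3\cV-iP_d$, a bounded operator from $L^2_-$ to $L^2_+$. For $j+k=n$ we put
$$G_{jk}=(I-P_d)\sigma_3(\varrho_{jk},\varrho_{kj}),\qquad\tau_{jk}=(j-k)\lambda .$$

\begin{lemma}\label{Gamma}
On $\Im\tau\ge0$, the operator $I+R_0(\tau)\cW$ has a uniformly bounded and continuous inverse on $L^2_-$, holomorphic in the interior. With $\cR(\tau)=(I+R_0(\tau)\cW)^{-1}R_0(\tau)$, one has
$$\Gamma:=\frac12\sum_{j+k=n}\tau_{jk}\Im\big(\sigma_3\cR(\tau_{jk})G_{jk}\big|G_{jk}\big)>0 .$$
\end{lemma}

\begin{proof}
Suppose that $\psi+R_0(\tau)\cW\psi=R_0(\tau)G$ with $P_dG=0$. Then $(\cH-iP_d-\tau)\psi=G$, so $(\cH-i-\tau)P_d\psi=0$. As $\tau+i$ is not real, $P_d\psi=0$. Thus
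$$\psi=R_0(\tau)F,\qquad F=G+\sigma_3\cV\psi .$$
If $G=0$, Lemma \ref{spec} gives $\psi=0$. The first claim now follows from the Fredholm alternative and the properties of $R_0$.

Take $G=G_{jk}$ and $\tau=\tau_{jk}$. Then $\Im(\sigma_3\psi|G)=\Im(\sigma_3\psi|F)$, so each term of $\Gamma$ has the form \eqref{flux} and is nonnegative. Suppose that the term $(n,0)$ vanishes. Then $\psi\in L^2$. Since $n\lambda>1$, the homogeneous radial equation in the proof of Lemma \ref{analytic} has no nonzero solution in $L^2(1,\infty)$. The argument given there shows that $\psi$ decays exponentially. Adding to $-\psi$ a radial element of the range of $P_d$, we obtain an exponentially decaying solution of \eqref{next}. This contradicts regularity.
\end{proof}

Define $a$ by $2/a=N(1/2-1/q)$. We have $2<a<4$ for small $\e_0$. On a time interval $(0,T)$ we use the spaces
$$\cS=L^2_tL^{2^*}_x\cap L^a_tL^q_x,\qquad\cS'=L^2_tL^{(2^*)'}_x+L^{a'}_tL^{q'}_x .$$
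Note that $\cS\subset L^2_tL^2_-$ and $L^2_tL^2_+\subset\cS'$. Given $C^1$ functions $\theta$ and $y$, let $\mathcal U(t,t')$ be the propagator of
$$i\partial_t\psi=\cH_0(t)\psi,\qquad\cH_0(t)=\sigma_3(\dot\theta-\Delta)+i\dot y\cdot\nabla .$$
It is the free group conjugated by phases and translations, so it obeys the dispersive estimates and the Strichartz estimates of \cite{KT}. We set $\cG F(t)=-i\int_0^t\mathcal U(t,t')F(t')dt'$ and
$$w(t)=(1+t/T_0)^s,\qquad T_0\ge1,\quad0\le s<1/4 .$$
We denote by $\cR(i\partial_t)$ the Fourier multiplier in time which acts on $e^{-i\tau t}$ as $\cR(\tau)$. The main estimate of this section is as follows.

\begin{proposition}\label{lin}
Let $\iota=T_0^{-1}+\sup_t(|\dot\theta-1|+|\dot y|)$ be small. Let $\psi\in\cS\cap C([0,T],L^2)$ solve $i\partial_t\psi=(\cH_0(t)+\cW)\psi+S+F$, and put $\mathcal D=\|w\,\mathcal U(t,0)\psi(0)\|_\cS+\|wF\|_{\cS'}$. Then
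\begin{align*}
\|w\psi\|_\cS&\lesssim\mathcal D+\|wS\|_{L^2L^2_+},\\
\big\|w\psi+\cR(i\partial_t)(\mathbf 1_{[0,T]}wS)\big\|_{L^2(0,T;L^2_-)}&\lesssim\mathcal D+o(1)\|wS\|_{L^2L^2_+},
\end{align*}
where $o(1)\to0$ as $\iota\to0$. The bounds are uniform in $T$, $T_0$, $\theta$ and $y$.
\end{proposition}

We first treat the free equation.

\begin{lemma}\label{Str}
Uniformly in $T$, $T_0$, $\theta$ and $y$, one has $\|w\cG F\|_\cS\lesssim\|wF\|_{\cS'}$. If $\sigma>2s$, one also has $\|w\,\mathcal U(t,0)h\|_\cS\lesssim\|\jx^\sigma h\|_2$.
\end{lemma}

\begin{proof}
Let $I_j=\{2^j\le1+t/T_0<2^{j+1}\}$. The operator $\mathbf 1_{I_j}\cG\mathbf 1_{I_k}$ vanishes for $j<k$. It is uniformly bounded from any dual admissible space to any admissible space. If both pairs equal $(a_1,q_1)$ and $j\ge k+2$, the dispersive estimate and H\"older's inequality bound its norm by $C2^{-(j-k)/a_1}$. Interpolate the case $a_1=2$ with the bound in which one of the two pairs is $(\infty,2)$. This gives $C2^{-(j-k)/a}$ when the pairs are $(2,2^*)$ and $(a,q)$, in either order. Since $s<1/a$ and $a'<2<a$, Young's inequality for sequences proves the first estimate.

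For the second we may assume $T_0=1$ and $\sigma<1/2$. On $I_0$ we use Strichartz's estimate. On $I_j$, $j\ge1$, we split $h$ at $|x|=2^{j/2}$. The outer part contributes $C2^{-j\sigma/2}\|\jx^\sigma h\|_2$, again by Strichartz's estimate. For either pair $(a_1,q_1)$, the inner part has $L^{q_1'}$ norm at most $C2^{j/a_1-j\sigma/2}\|\jx^\sigma h\|_2$. By the dispersive estimate it contributes the same amount. It remains to multiply by $2^{js}$ and sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Let $\cG^w=w\cG w^{-1}$, and let $\cG_0$ be the operator $\cG$ for $\dot\theta=1$, $\dot y=0$. As maps $L^2_+\to L^2_-$, their kernels are $O(\langle t-t'\rangle^{s-N/2})$, which is integrable. For each fixed value of $t-t'>0$, the difference of the kernels tends to $0$ with $\iota$ in Hilbert--Schmidt norm, uniformly in $t'$. Indeed, the kernel of $e^{i(t-t')\Delta}$ is bounded and continuous. By dominated convergence and Young's inequality, $\cG^w-\cG_0$ is $o(1)$ from $L^2L^2_+$ to $L^2L^2_-$.

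The symbol of $\cG_0$ is $-R_0(\tau)$. By Lemma \ref{Gamma} and the Paley--Wiener theorem, $I-\cG_0\cW$ has a bounded causal inverse on $L^2(\R;L^2_-)$, hence on $L^2(0,T;L^2_-)$. Moreover $(I-\cG_0\cW)^{-1}\cG_0=-\cR(i\partial_t)$. Duhamel's formula reads
$$(I-\cG^w\cW)w\psi=\cG^w(wS)+w\,\mathcal U(t,0)\psi(0)+w\cG F .$$
A Neumann series and Lemma \ref{Str} give the second estimate. In particular $\|w\cW\psi\|_{L^2L^2_+}\lesssim\mathcal D+\|wS\|_{L^2L^2_+}$. Another application of Lemma \ref{Str} gives the first estimate.
\end{proof}

\section{Asymptotic stability}\label{S5}

Both main theorems will follow from the next one.

\begin{theorem}\label{main}
Let $(\e,\nu)\in\cO$ be regular, with $\lambda>\e$. Assume that the orbit of $Q$ is stable in $H^1$ for \eqref{eq}, global existence included. Then $Q$ is asymptotically stable in $\Sigma_\sigma$ for every $\sigma>\e$, with $Q_+=Q_{\omega_+}$.
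\end{theorem}

For $\omega$ near $1$, apply Lemma \ref{profile} at $(\e,\nu\omega^\kappa)$ and rescale as in the definition of $Q_\omega$. We obtain $\phi$, $\ell$ and $\varrho$ depending on $\omega$, which satisfy \eqref{res} with $\omega-\Delta$ in place of $1-\Delta$. For $\xi=(\theta,y,v,\omega,z)$ let
$$\varphi=e^{iv\cdot x}\phi,\qquad\Phi(\xi)=e^{i\theta}\varphi(\cdot-y).$$
We always take $(v,\omega,z)$ close to $(0,1,0)$, and we state the estimates in the frame $\theta=0$, $y=0$. The letter $\gamma$ denotes a small positive constant. The function $\Phi$ and its derivatives in $(x,\xi)$ are $O(e^{-\gamma|x|})$.

Since $\phi$ may vanish far from the origin and $g$ is not smooth at $0$, the remainder $\tilde\varrho=\varrho-\sum_{j+k=n}z^j\bar z^k\varrho_{jk}$ needs some care. We write $g'$ for the real derivative of $g$.

\begin{lemma}\label{rough}
For all $x\in\R^N$ and $h\in\C$,
\begin{gather}
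|\tilde\varrho|+|\nabla_{x,\omega}\tilde\varrho|+|z||\nabla_z\tilde\varrho|\lesssim|z|^{n+1}e^{-\gamma|x|},\label{r1}\\
|g'(\Phi+h)-g'(\Phi)|\,|\partial_\xi\Phi|\lesssim e^{-\gamma|x|}\big(|z|^n+|h|+|h|^{p^*}\big).\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
Put $Z=ze^{\lambda|x|}$. By the strict decay rates in Lemma \ref{profile}, $\phi=Q_\omega(1+\pi(Z))$, where $\pi$ is a polynomial of degree at most $n-1$ in $(Z,\bar Z)$ without constant term. Its coefficients are bounded, and their first derivatives in $(x,\omega)$ are $O(\jx)$. Also $Q_\omega e^{(n-1)\lambda|x|}$ decays exponentially.

We treat separately the two powers $g_\beta(u)=|u|^{\beta-1}u$, $\beta\in\{p,p^*\}$. Note that $(n-1)\beta\ge n+1$. The Taylor remainder of order $n$ of $g_\beta(1+\pi(Z))$ is $O(|Z|^{n+1})$ for $|Z|\le1$ and $O(|Z|^{(n-1)\beta})$ for $|Z|\ge1$. The same holds for its derivatives in the coefficients of $\pi$, and for $|Z|$ times its gradient in $Z$. After multiplication by $Q_\omega^\beta$, both bounds are at most $|z|^{n+1}(Q_\omega e^{(n-1)\lambda|x|})^\beta$. The rest of $\tilde\varrho$ comes from $\ell$ and is a polynomial in $(z,\bar z)$ with exponentially decaying coefficients. This proves \eqref{r1}.

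Next, we have
\begin{equation}\label{gp}
|g_\beta'(\Phi+h)-g_\beta'(\Phi)|\lesssim(|\Phi|+|h|)^{\beta-2}|h|,
\end{equation}
and $|\partial_\xi\Phi|\lesssim\jx Q_\omega e^{\lambda|x|}(1+|Z|)^{n-2}$. If $\beta\ge2$, \eqref{r2} is immediate. Let $\beta<2$. Where $|Z|$ is small, $|\Phi|\gtrsim Q_\omega$, and the product is $O(\jx Q_\omega^{\beta-1}e^{\lambda|x|}|h|)$. This suffices because $\beta-1>\frac13>\lambda$. Elsewhere the product is $O(e^{-\gamma|x|}|z|^{n-2}|h|^{\beta-1})$. By Young's inequality,
$$|z|^{n-2}|h|^{\beta-1}\le|h|+|z|^{(n-2)/(2-\beta)}\le|h|+|z|^n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. The reduced Hamiltonian system.} Equation \eqref{eq} is $\partial_tu=-iE'(u)$. At $\xi=(0,0,0,1,0)$ the range of $d\Phi$ is the real span of \eqref{basis}. So the $\Omega$-orthogonal projection $\Pi_\xi$ onto the range of $d\Phi(\xi)$ is well defined and smooth in $\xi$. Define $X(\xi)$ and $R(\xi)$ by
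\begin{equation}\label{XR}
-iE'(\Phi)=d\Phi\,X+R,\qquad\Pi_\xi R=0 .
\end{equation}
For $X^0=(\omega+|v|^2,2v,0,0,-i\ell z)$, a direct computation gives $-iE'(\Phi)-d\Phi\,X^0=-ie^{iv\cdot x}\varrho$. Hence, by \eqref{r1}, $X$ and $R$ are $C^1$ and $X=X^0+O(|z|^n)$. Moreover, in $L^2_+$ and as $(v,\omega,z)\to(0,1,0)$,
\begin{equation}\label{R}
i\vec R=S+o(|z|^n),\qquad i\nabla_z\vec R=\nabla_zS+o(|z|^{n-1}),\qquad\nabla_{\theta,y,v,\omega}R=O(|z|^n),
\end{equation}
where $S:=\sum_{j+k=n}z^j\bar z^kG_{jk}$.

By \eqref{XR}, $\Omega(d\Phi X,d\Phi Y)=d(E\circ\Phi)Y$ for every $Y$. The choices $Y=X,\partial_\theta,\partial_y$ show that the vector field $X$ conserves the energy, mass and momentum of $\Phi$. Since $\phi$ is radial, these are $E(\phi)+\frac12|v|^2\|\phi\|_2^2$, $\|\phi\|_2^2$ and $v\|\phi\|_2^2$. As $M'(1)>0$, we can define $\mathsf e$ by $\mathsf e(M(\omega))=E(Q_\omega)$. Then $X$ conserves
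$$J(\omega,z):=E(\phi)-\mathsf e(\|\phi\|_2^2).$$
The $C^2$ functional $E-\mathsf e(\|\cdot\|_2^2)$ vanishes, with its derivative, at every $Q_\omega$. By \eqref{norm}, its Hessian at $Q$ takes the value $\lambda|z|^2$ on $z\phi_{10}+\bar z\phi_{01}$. Therefore
$$J=\big(\tfrac\lambda2+o(1)\big)|z|^2,\qquad dJ=\lambda\Re(\bar z\,dz)+o(|z|).$$
Define $Y_J$ by $\Omega(d\Phi Y_J,d\Phi Y)=dJ\,Y$ for all $Y$. At the base point the $z$-directions are $\Omega$-orthogonal to the others, because they belong to different eigenvalues. On them $\Omega$ equals $\Re(iz\bar z')$, by \eqref{norm}. Hence
\begin{equation}\label{YJ}
Y_J=(0,0,0,0,-i\lambda z)+o(|z|).
\end{equation}

\textbf{Step 2. Modulation.} From here on $o(1)$ denotes quantities that tend to $0$ as $u_0\to Q$ in $\Sigma_\sigma$, uniformly in time. By orbital stability and the implicit function theorem, there is a $C^1$ curve $\xi(t)$, with $\theta(0),y(0)=o(1)$, such that
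$$u=\Phi(\xi)+r,\qquad\Pi_\xi r=0,\qquad r=e^{i\theta}\eta(\cdot-y).$$
We fix a positive number $e_0=o(1)$ with
$$\|\eta(0)\|_{\Sigma_\sigma}+\sup_{t\ge0}\big(\|\eta\|_{H^1}+|z|+|v|+|\omega-1|\big)\le e_0 .$$
Let $\zeta=\dot\xi-X$ and $\mathcal N=g(\Phi+r)-g(\Phi)-g'(\Phi)r$. Then
\begin{equation}\label{req}
\partial_tr=-iE''(\Phi)r+i\mathcal N+R-d\Phi\,\zeta .
\end{equation}
For a constant $Y$, differentiate $\Omega(r,d\Phi Y)=0$ in time. The symmetry of $E''$ and the derivative of \eqref{XR} give $\Omega(-iE''(\Phi)r,d\Phi Y)=-\Omega(r,d^2\Phi(X,Y)+dR\,Y)$. We obtain, for every $Y$,
\begin{equation}\label{mod}
\Omega(d\Phi\,\zeta,d\Phi Y)=\Omega(r,d^2\Phi(\zeta,Y))-\Omega(r,dR\,Y)-\langle\mathcal N,d\Phi Y\rangle .
\end{equation}
By \eqref{r2}, the last term is $O\big(|Y|\,\|\eta\|_{2^*}(|z|^n+\|\eta\|_{2^*})\big)$. With \eqref{R}, this gives
\begin{equation}\label{zeta}
|\zeta|\lesssim\|\eta\|_{2^*}\big(|z|^{n-1}+\|\eta\|_{2^*}\big).
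\end{equation}
In particular $|\dot\theta-1|+|\dot y|=o(1)$. Since $\dot J=dJ\,\zeta=-\Omega(d\Phi\,\zeta,d\Phi Y_J)$, formulas \eqref{mod}, \eqref{R} and \eqref{YJ} yield
\begin{equation}\label{Jdot}
\dot J=\frac12\sum_{j+k=n}\tau_{jk}\Im\big(\sigma_3\vec\eta\,\big|\,z^j\bar z^kG_{jk}\big)+o(1)\big(|z|^{2n}+\|\eta\|_{2^*}^2\big).
\end{equation}

\textbf{Step 3. The radiation.} Since $\e<\lambda<1/(n-1)$, we can choose the parameters of the weight $w$ so that
$$\e<2s<\min\Big\{\sigma,\frac1{n-1}\Big\},\qquad T_0=e_0^{2-2n}.$$
On $(0,T)$ put $\cZ=\|wz^n\|_{L^2}$, and assume that $\|w\eta\|_\cS\le Ke_0$. The constant $K$ will be fixed below. The terms $o(1)$ may depend on $K$, but the other constants do not.

By \eqref{gp}, for $0\le\vartheta\le1$,
$$|g'(\varphi+\vartheta\eta)-g'(Q)|\lesssim\mathsf V:=|\eta|^{p-1}+|\eta|^{p^*-1}+\mathbf 1_{N<6}\,e^{-\gamma|x|}|\eta|+|g'(\varphi)-g'(Q)| .$$
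The last three terms are $o(1)$ in $L^\infty_tL^{N/2}_x$. For the first, let $1/m=1-q/a=(p-1)\e/2$. Since $2s>\e$, H\"older's inequality gives
$$\big\||\eta|^{p-1}h\big\|_{L^{a'}L^{q'}}\le\|w^{1-p}\|_{L^m}\|w\eta\|_\cS^{p-1}\|h\|_\cS\lesssim\big(T_0^{\e/2}Ke_0\big)^{p-1}\|h\|_\cS .$$
Now $T_0^{\e/2}e_0=e_0^{1-(n-1)\e}=o(1)$. Thus
\begin{equation}\label{small}
\|\mathsf Vh\|_{\cS'}\le o(1)\|h\|_\cS .
\end{equation}

In the moving frame, \eqref{req} becomes
\begin{equation}\label{eta}
i\partial_t\eta=(\dot\theta-\Delta+i\dot y\cdot\nabla)\eta-\big(g(\varphi+\eta)-g(\varphi)\big)+iR-i\,d\Phi\,\zeta .
\end{equation}
We write this as $i\partial_t\vec\eta=(\cH_0(t)+\cW)\vec\eta+S+F$. The term $F$ consists of $O(\mathsf V|\eta|)$, of $i\vec R-S$, of the term in $\zeta$, and of $iP_d\vec\eta$. The last one is $o(1)\|\eta\|_{2^*}$ in $L^2_+$, because $\Pi_\xi r=0$. By \eqref{R}, \eqref{zeta} and \eqref{small}, $\|wF\|_{\cS'}\le o(1)(\cZ+\|w\eta\|_\cS)$. Put $h_{jk}=\mathbf 1_{[0,T]}wz^j\bar z^k$. Proposition \ref{lin} and Lemma \ref{Str} give
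\begin{equation}\label{rad}
\|w\eta\|_\cS\lesssim e_0+\cZ,\qquad w\vec\eta=-\sum_{j+k=n}\cR(i\partial_t)(h_{jk}G_{jk})+O(e_0)+o(\cZ)\quad\text{in }L^2(0,T;L^2_-).
\end{equation}

\textbf{Step 4. Damping of the internal mode.} Let $h=e^{i\tau_{jk}t}h_{jk}$, so that $\|h\|_2=\cZ$. We have $\dot z=-i\lambda z+o(|z|)+O(|\zeta|)$ and $\dot w/w=o(1)$. By \eqref{zeta} and \eqref{rad}, $\|\dot h\|_{L^2(0,T)}=o(e_0+\cZ)$. It follows that
$$\|h\|_\infty^2\le e_0^{2n}+2\cZ\|\dot h\|_{L^2(0,T)}=o\big((e_0+\cZ)^2\big).$$
After an integration by parts, we see that the Fourier transform of $h$ is $o(e_0+\cZ)$ in $L^2$ outside any fixed neighborhood of $0$. Since $\cR$ is bounded and continuous, and the $\tau_{jk}$ are distinct, Plancherel's theorem has two consequences. First, $\cR(i\partial_t)$ may be replaced by $\cR(\tau_{jk})$ in \eqref{rad}. Second, two different functions $h_{jk}$ have scalar product $o((e_0+\cZ)^2)$. Thus \eqref{Jdot} gives
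$$\int_0^Tw^2\dot J\,dt=-\Gamma\cZ^2+O(e_0\cZ)+o\big((e_0+\cZ)^2\big).$$
Since $0\le J\lesssim|z|^2$, the left side is at least $-Ce_0^2-C\int_0^T(w^2)'|z|^2dt$. Since $2s<1/(n-1)$,
$$\int_0^T(w^2)'|z|^2dt\le\frac{2s}{T_0}\cZ^{2/n}\Big(\int_0^\infty(1+t/T_0)^{2s-\frac n{n-1}}dt\Big)^{\frac{n-1}n}\lesssim T_0^{-1/n}\cZ^{2/n}=e_0^{2-2/n}\cZ^{2/n}.$$
As $\Gamma>0$ by Lemma \ref{Gamma}, we conclude that $\cZ\lesssim e_0$. Then \eqref{rad} gives $\|w\eta\|_\cS\le Ce_0$ with $C$ independent of $K$. We fix $K=2C$. By continuity in $T$,
\begin{equation}\label{global}
\|wz^n\|_{L^2(0,\infty)}+\|w\eta\|_{\cS(0,\infty)}\lesssim e_0 .
\end{equation}

\textbf{Step 5. Convergence.} On bounded time intervals $\nabla u\in\cS$; see \cite[Proposition 3.3]{JJLV}, and \cite{Caz} if $\nu=0$. Differentiating \eqref{eta} in $x_l$ gives $i\partial_t\partial_l\vec\eta=(\cH_0(t)+\cW)\partial_l\vec\eta+F_l$. Here $F_l$ consists of $O(\mathsf V|\partial_l\eta|)$ and of the terms coming from
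$$\big(g'(\varphi+\eta)-g'(\varphi)\big)\partial_l\varphi,\qquad\partial_l(R-d\Phi\,\zeta),\qquad P_d\partial_l\vec\eta .$$
By \eqref{r2}, \eqref{R} and \eqref{zeta}, these three terms are $O(|z|^n+\|\eta\|_{2^*})$ in $L^{(2^*)'}$. Proposition \ref{lin} with $s=0$, together with \eqref{small} and \eqref{global}, gives $\nabla\eta\in\cS(0,\infty)$. The same bounds then show that $(i\partial_t+\Delta)r$ and its gradient lie in $\cS'(0,\infty)$. By Strichartz's estimates, $e^{-it\Delta}r(t)$ converges in $H^1$ to some $u_+$, and $\|u_+\|_{H^1}\le e_0$. In particular $\|\eta(t)\|_{2^*}\to0$, so $\zeta\to0$.

The function $|z|^{2n}$ is integrable and has a bounded derivative, so $z\to0$. Take $Y=\partial_\theta$ and $Y=\partial_y$ in \eqref{mod}, and use the last bound in \eqref{R}. We find that the time derivatives of $\|\phi\|_2^2$ and $v\|\phi\|_2^2$ are $O(|z|^{2n}+\|\eta\|_{2^*}^2)$, hence integrable. Since $z\to0$ and $M'>0$, it follows that $\omega\to\omega_+$ and $v\to v_+$, with $|\omega_+-1|+|v_+|\le e_0$. Thus $\varphi\to e^{iv_+\cdot x}Q_{\omega_+}$ in $H^1$. Finally $\dot\xi-X^0\to0$, which gives the limits of $\dot\theta$ and $\dot y$.
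\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $q_N$ be the exponent corresponding to $\e_0$. For \eqref{NLS}, Proposition \ref{min} shows that $\mathcal M_c$ is the orbit of a rescaling of $Q^{\e,\nu(c)}$, with $\lambda>\e$. This orbit is stable by \cite[Theorem 1.6]{JJLV}. By Theorem \ref{FGR}, the point $(\e,\nu(c))$ is regular outside a closed countable set of masses, and there Theorem \ref{main} applies. The limit $Q_+$ corresponds to the parameter $\nu\omega_+^\kappa$. This lies in $(0,\nu_0)$ when $u_0$ is close to $Q$, so $Q_+$ is a ground state by Proposition \ref{min}.

For \eqref{pure}, scaling reduces the problem to frequency $1$. Orbital stability is due to \cite{CL}, and $\lambda>\e$ by \eqref{lambda}. We apply Theorem \ref{FGR} on $\{\nu=0\}$, and then Theorem \ref{main}. If $(\e,0)$ is regular, so is $(\e,\nu)$ for all small $\nu$, which proves the last assertion of Theorem \ref{thm2}.
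\end{proof}

\end{document}
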